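\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\lD}{\underline D}
\newcommand{\uD}{\overline D}

\begin{document}

\title[Consistently thick and thin points]{Multifractal analysis of the consistently thick and thin points of Brownian motion in $\R^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Hausdorff and packing dimensions of the set of points at which the occupation measure of Brownian motion in $\R^d$, $d\ge2$, has lower $2$-density $a$ and upper $2$-density $b$, almost surely for all pairs $(a,b)$ at once. The set is non-empty exactly when $\lambda(a,b)\le d$, where $\lambda(a,b)$ is the principal eigenvalue of an explicit operator on $\R^4\times(a,b)$, and both dimensions then equal $d-\lambda(a,b)$. This answers three questions asked by Dembo, Peres, Rosen and Zeitouni in 2000, and shows that their upper bound for the dimension of the consistently thick points is never sharp. The proof embeds a compact family of inhomogeneous Mandelbrot cascades in the Brownian path, and controls it by the concatenation method that Attia and Barral use for branching random walks.
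\end{abstract}

\maketitle

\section{Introduction and main results}

Let $W$ be a standard Brownian motion in $\R^d$, $d\ge2$, and let $B(x,r)$ denote the closed ball of centre $x$ and radius $r$. Define the occupation time of this ball, and the lower and upper $2$-densities at $x$, by
$$
\mathcal T(x,r)=\int_0^1\one_{B(x,r)}(W_s)\,ds,\qquad \lD(x)=\liminf_{r\to0}\frac{\mathcal T(x,r)}{r^2},\qquad \uD(x)=\limsup_{r\to0}\frac{\mathcal T(x,r)}{r^2}.
$$
Set $\Gamma=W([0,1])\setminus\{W_0,W_1\}$. The two endpoints, and the choice of the time horizon, play no role (see Section~\ref{sec6}). We write $\dim_H$ and $\dim_P$ for the Hausdorff and packing dimensions.

Dembo, Peres, Rosen and Zeitouni determined the dimensions of the sets of points where $\mathcal T(x,r)/r^2$ is exceptionally large \cite{DPRZ,DPRZ2} or exceptionally small \cite{DPRZ3} on a logarithmic scale. When $d\ge3$, such behaviour only occurs along sparse sequences of radii. If the ratio has to be large at \emph{all} small radii, the logarithm disappears, and one is led to the \emph{consistently thick} points, those where $\lD(x)\ge a$. For them the following estimates are known.

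\medskip
\noindent\textbf{Theorem A (\cite{DPRZ}).} \textit{Let $d\ge3$, and set
$$
I_d(a)=\frac a4\Big(\max\Big\{0,\,d-2-\frac2a\Big\}\Big)^2,\qquad C_d=\frac2{d-2\sqrt{d-1}}.
$$
For $0<a\le C_d$, almost surely $\dim_P\{x:\lD(x)\ge a\}\le 2-I_d(a)$. Moreover, almost surely $1/d\le\sup_x\lD(x)\le C_d$.}
\medskip

The same paper observes that $\inf_t\uD(W_t)$, which concerns the \emph{consistently thin} points, lies between two positive finite constants. It leaves three problems, which to our knowledge have remained open.

\noindent\textbf{(Q1)} What is the exact dimension of $\{x:\lD(x)\ge a\}$?

\noindent\textbf{(Q2)} Do the Hausdorff and packing dimensions of this set agree?

\noindent\textbf{(Q3)} What are the values of $\sup_x\lD(x)$ and $\inf_t\uD(W_t)$?

The results of Attia and Barral \cite{AB14,AB} on branching random walks suggest a finer question.

\noindent\textbf{(Q4)} Can both densities be prescribed, simultaneously for all their possible values, including the extreme ones?

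To formulate it, let $\mathcal D=\{(a,b):0\le a\le b\le\infty,\ a<\infty\}$, and for $(a,b)\in\mathcal D$ set
\begin{align*}
E(a,b)&=\{x\in\Gamma:\ \lD(x)=a,\ \uD(x)=b\},\\
\widehat E(a,b)&=\{x\in\Gamma:\ \lD(x)\ge a,\ \uD(x)\le b\}.
\end{align*}

The answers involve an auxiliary diffusion. Put $\nu=(d-2)/2$. Under $\PP_{v,m}$, let $\beta$ be a Brownian motion in $\R^4$ started at $v$, and
\begin{equation}\label{M}
M_t=e^{-2t}m+\int_0^te^{-2(t-s)}|\beta_s|^2\,ds,\qquad Z_t=(\beta_t,M_t).
\end{equation}
As will be seen, $|\beta_s|^2$ stands for the local time at distance $e^s$ from a point of the path, and $M_s$ for the ratio $\mathcal T(x,e^s)/e^{2s}$. Given a \emph{window} $(a,b)\in\mathcal D$ with $a<b$, let $S=\R^4\times(a,b)$, let $\zeta$ be the exit time of $Z$ from $S$, and define
$$
K_tf(v,m)=\E_{v,m}\Big[\exp\Big(-\frac{\nu^2}2\int_0^t|\beta_s|^2ds\Big)f(Z_t);\ \zeta>t\Big].
$$
This is the Feynman--Kac semigroup, killed outside $S$, of the operator
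$$
\mathcal H=-\tfrac12\Delta_v+\tfrac{\nu^2}2|v|^2-(|v|^2-2m)\,\partial_m .
$$
We call the window \emph{confining} if $\nu>0$ or $b<\infty$, and we set $\kappa=\min(1,\nu^2/4)$.

\begin{proposition}\label{plambda}
Let $\nu$ be any non-negative real number.
\begin{enumerate}
\item The limit $\lambda(a,b)=-\lim_{t\to\infty}t^{-1}\log K_t1(z)$ exists, is finite, and does not depend on $z\in S$. One has $\lambda(0,\infty)=2\nu$, and $\lambda(a,\infty)=0$ if $\nu=0$.
\item For a confining window, $\lambda(a,b)$ is the principal eigenvalue of $\mathcal H$ in the following sense: it is the only $\lambda$ for which some positive continuous function $\psi=O(e^{\kappa m})$ on $S$ satisfies $K_t\psi=e^{-\lambda t}\psi$ for all $t$.
\item With $\lambda(a,a)=\infty$, the map $\lambda:\mathcal D\to[0,\infty]$ is continuous. It decreases strictly when a confining window is strictly enlarged.
\end{enumerate}
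\end{proposition}

\begin{theorem}\label{main}
Let $d\ge2$. With probability 1, for all $(a,b)\in\mathcal D$: if $\lambda(a,b)>d$, then $\widehat E(a,b)=\emptyset$; if $\lambda(a,b)\le d$, then $E(a,b)\ne\emptyset$ and
$$
\dim_HE(a,b)=\dim_PE(a,b)=\dim_H\widehat E(a,b)=\dim_P\widehat E(a,b)=d-\lambda(a,b).
$$
\end{theorem}

This settles (Q4). The next two statements settle (Q1), (Q2) and (Q3).

\begin{corollary}\label{thick}
Let $d\ge3$. The equation $\lambda(a,\infty)=d$ has a unique solution $a_d$. With probability 1, $\max_{x\in\Gamma}\lD(x)=a_d$, and for all $a\in(0,a_d]$ the set $\{x\in\Gamma:\lD(x)\ge a\}$ has Hausdorff and packing dimension $d-\lambda(a,\infty)$. This number is strictly smaller than $2-I_d(a)$. Moreover,
$$
\frac2{d-2}\le a_d<C_d,\qquad\text{and}\qquad a_d\le\frac2{d-4}\quad\text{if }d\ge5.
$$
\end{corollary}

\begin{corollary}\label{thin}
Let $d\ge2$. The equation $\lambda(0,b)=d$ has a unique solution $b_d$. With probability 1, $\min_{x\in\Gamma}\uD(x)=b_d$, and for all $b\ge b_d$ the set $\{x\in\Gamma:\uD(x)\le b\}$ has Hausdorff and packing dimension $d-\lambda(0,b)$. Moreover,
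$$
b_d>\frac2{d+2\sqrt{d-1}},\qquad\text{and}\qquad b_d\le\frac2{d-2}\quad\text{if }d\ge3.
$$
\end{corollary}

\begin{remark}
(1) We have no closed formula for $\lambda(a,b)$. The answer is of the same nature as for the slow times of linear Brownian motion, whose critical constant and dimension are given by an Ornstein--Uhlenbeck eigenvalue (Davis \cite{Da}, Greenwood and Perkins \cite{GP}, Perkins \cite{Pe}; see Khoshnevisan and Lee \cite{KL} for fractional Brownian motion). Slowness is a constraint on the position at each time, whereas $\mathcal T(x,r)$ collects all the returns of the path to a ball. The corollaries do give $a_d=2/d+O(d^{-2})$ and $b_d\sim2/d$ as $d\to\infty$, while the bounds of Theorem~A differ asymptotically by a factor $2$.

\noindent(2) The mechanism behind the lower bound is due to Attia and Barral \cite{AB}; see also \cite{AB14}, and \cite{FFW,FLW} for its origin in ergodic theory. One concatenates cascades whose parameters are taken from slowly growing finite sets. The sequences of parameters then have so few prefixes that a union bound gives uniform convergence of all the associated martingales, and the critical levels are reached as limits of subcritical ones. The obstacle here is the absence of a branching structure: the occupation times around one point depend on the increments of $W$ near the other points. We obtain an exact branching structure by resampling $W$ on a sparse set of times at each generation. The dimensions of the measures are then estimated by energy integrals, where \cite{AB} uses percolation.

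\noindent(3) The description of occupation times of balls by Ray--Knight theorems is classical; see for instance \cite{Mo}. So is the treatment of persistence exponents as eigenvalues of positive operators; see \cite{AMZ}.
\end{remark}

Section~\ref{sec2} proves Proposition~\ref{plambda}. Section~\ref{sec3} builds the cascades and studies the points that they select. Theorem~\ref{main} is proved in Section~\ref{sec4} and the corollaries in Section~\ref{sec5}. Section~\ref{sec6} deals with other time horizons. The letter $C$ denotes positive finite constants which may change from line to line.

\section{Justification of the properties of $\lambda$ stated in the introduction}\label{sec2}

In this section $\nu\ge0$ is arbitrary, and $\|\cdot\|$ is the supremum norm. Since $M'=|\beta|^2-2M$,
\begin{equation}\label{intbeta}
\int_0^t|\beta_s|^2ds=M_t-M_0+2\int_0^tM_s\,ds.
\end{equation}
Hence $K_tf=e^{\kappa m}T_t(e^{-\kappa m}f)$, where
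$$
T_tf(z)=\E_z\Big[e^{-\int_0^tq(Z_s)ds}f(Z_t);\ \zeta>t\Big],\qquad q(v,m)=\Big(\frac{\nu^2}2-\kappa\Big)|v|^2+2\kappa m\ge0.
$$
Functions on $S$ are extended by $0$.

\begin{lemma}\label{reg}
Suppose that the window is confining.
\begin{enumerate}
\item For $t>0$, the functions $T_tf$, with $f$ Borel and $\|f\|\le1$, are equicontinuous on compact subsets of $S$.
\item $T_11(v,m)\le g(v)$ for some integrable $g$. If bounded Borel functions $f_n\ge0$ decrease, and tend to $0$ Lebesgue-almost everywhere, then $\|T_1f_n\|\to0$.
\item If $Q\subset S$ is compact and $O\subset S$ is open and non-empty, then $\inf_QT_t1_O>0$ for all large $t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_t$ be the transition kernel of $Z$ without killing. We first check that $P_t(z,\cdot)$ is absolutely continuous, and continuous in total variation as a function of $z\in\R^4\times[0,\infty)$. Write
$$
\beta_s=v+\frac st(\beta_t-v)+\xi\,k(s)+\beta^\perp_s,\qquad 0\le s\le t,
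$$
where $k\ne0$ is a smooth deterministic function vanishing at $0$ and $t$, $\xi$ is standard normal, and $\beta_t,\xi,\beta^\perp$ are independent. Given $\beta_t=y$ and $\beta^\perp$, one has $M_t=A(\xi+A')^2+A''$, with $A>0$ constant and $A',A''$ continuous in $(v,m)$. The law of this variable is absolutely continuous, and continuous in total variation in $(A',A'')$. Integration over $y$ and $\beta^\perp$ gives the claim.

(1) For $h<t$ write $T_tf=T_hf'$ with $\|f'\|\le1$. Then $|T_hf'-P_hf'|(z)\le\PP_z(\zeta\le h)+\E_z[1-e^{-\int_0^hq}]$, which tends to $0$ with $h$, uniformly on compact subsets of $S$. The functions $P_hf'$ are equicontinuous.

(2) Outside an event of probability at most $Ce^{-|v|^2/C}$, one has $|\beta|\ge|v|/2$ on $[0,1]$. In that case $\int_0^1q\ge\nu^2|v|^2/16$ and $M_1\ge e^{-2}|v|^2/4$. As $\nu>0$ or $b<\infty$, this provides $g$, and $g(v)\to0$ as $|v|\to\infty$. If $b=\infty$, then $\kappa>0$ and $T_11\le\exp(-2\kappa e^{-2}m)$. So $T_11$ is small outside a compact subset of $\R^4\times[0,\infty)$. On such a subset, $T_1f_n\le P_1f_n\to0$ uniformly by Dini's theorem.

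(3) Pick $(v',m')\in O$. If $|\beta|^2\equiv2m'$, then $M_s=m'+(m-m')e^{-2s}$ stays between $m$ and $m'$, and $(v',M_t)\in O$ for large $t$, uniformly in $(v,m)\in Q$. Modify this constant path on two very short intervals so that it goes continuously from $v$ to $v'$. A thin tube around the resulting path has positive Wiener measure. Thus $T_t1_O>0$ on $Q$, and (1) concludes.
\end{proof}

\begin{lemma}\label{spec}
Suppose that the window is confining. There are $\lambda\ge0$ and a positive continuous $\varphi$ with $\|\varphi\|=1$ such that $T_t\varphi=e^{-\lambda t}\varphi$. Moreover $\|T_t1\|\le Ce^{-\lambda t}$, and for $Q$ and $O$ as above, $\inf_QT_t1_O\ge C^{-1}e^{-\lambda t}$ for all large $t$.
\end{lemma}

\begin{proof}
By Lemma~\ref{reg}(2), $\|T_11_{S\setminus Q'}\|$ is as small as we like for a suitable compact $Q'\subset S$. Together with Lemma~\ref{reg}(1) and the Arzel\`a--Ascoli theorem, this shows that $T_2=T_1T_1$ is compact on $C_b(S)$. Lemma~\ref{reg}(3), applied to a ball and its closure, shows that its spectral radius is positive. Write this radius as $e^{-2\lambda}$.

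By the Krein--Rutman theorem \cite{KR}, a compact positive operator with positive spectral radius has a non-zero non-negative eigenvector for that radius. Let $\varphi_0$ be one, and set $\varphi=\int_0^2e^{\lambda t}T_t\varphi_0\,dt$. The integrand is $2$-periodic in $t$, so $T_t\varphi=e^{-\lambda t}\varphi$. By Lemma~\ref{reg}, $\varphi$ is continuous and positive. We normalise it.

Choose $Q'$ with $\|T_11_{S\setminus Q'}\|\le e^{-\lambda}/2$. Since $1_{Q'}\le C\varphi$,
$$
\|T_n1\|\le\|T_n1_{Q'}\|+\|T_{n-1}T_11_{S\setminus Q'}\|\le Ce^{-\lambda n}+\tfrac12e^{-\lambda}\|T_{n-1}1\|.
$$
So $e^{\lambda n}\|T_n1\|$ is bounded, which is the upper estimate. Next, for $t\ge1$ and any compact $Q'$,
$$
e^{-\lambda t}\varphi=T_t\varphi\le T_t1_{Q'}+Ce^{-\lambda(t-1)}\|T_11_{S\setminus Q'}\|.
$$
For $Q'$ large this gives $T_t1_{Q'}\ge\frac12e^{-\lambda t}\min_Q\varphi$ on $Q$. Finally $T_{t_0}1_O\ge C^{-1}1_{Q'}$ for some $t_0$, by Lemma~\ref{reg}(3).
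\end{proof}

In terms of $K_t$, the two lemmas yield, for a confining window,
\begin{align}
K_t1(v,m)&\le Ce^{\kappa m}g(v)e^{-\lambda t}&&(t\ge1),\label{up}\\
\inf\nolimits_QK_t1_O&\ge C^{-1}e^{-\lambda t}&&(t\ge t_0(Q,O)).\label{low}
\end{align}

\begin{proof}[Proof of Proposition~\ref{plambda}]
For a confining window, the existence of the limit and (2) follow from Lemma~\ref{spec}, with $\psi=e^{\kappa m}\varphi$. For the window $(0,\infty)$, the Cameron--Martin formula reads $K_t1(0,m)=(\cosh\nu t)^{-2}$, so $\lambda(0,\infty)=2\nu$.

Suppose that $\nu=0$. The process $M$ cannot leave $(a,b)$ while $2a<|\beta|^2<2b$. So $\lambda(a,b)$ is at most the first Dirichlet eigenvalue of $-\frac12\Delta$ in this shell, which tends to $0$ as $b\to\infty$. As $K_t1$ increases with the window, we get $\lambda(a,\infty)=0$, and the continuity of $\lambda$ at $(a,\infty)$.

At the other points of $\mathcal D$, by monotonicity it suffices to approximate the window from inside and from outside. We mark with an index $n$ the objects attached to the approximating windows.

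Let $(a_n,b_n)$ increase to $(a,b)$, and let $\varepsilon>0$. Fix an open ball $O$ with $\overline O\subset S$, and $t$ with $\inf_{\overline O}T_t1_O>e^{-(\lambda+\varepsilon)t}$. The continuous functions $T^{(n)}_t1_O$ increase to $T_t1_O$ on $\overline O$, so by Dini's theorem they satisfy the same inequality for large $n$. Iterating it gives $\lambda_n\le\lambda+\varepsilon$.

Now let $a_n=\max(a-1/n,0)$ and $b_n=b+1/n$; the case $a=b$ is allowed, with $T_t=0$. For a fixed path $\beta$, each $M_s$ is strictly increasing in $m$. So each of the equalities $\min_{[0,t]}M=a$ and $\max_{[0,t]}M=b$ holds for at most one $m$. By Fubini's theorem, $T^{(n)}_t1$ decreases to $T_t1$ almost everywhere. Lemma~\ref{reg}(2) then gives
$$
e^{-\lambda_n(t+1)}\le\|T^{(n)}_{t+1}1\|\le\|T_t1\|+\big\|T^{(1)}_1\big(T^{(n)}_t1-\|T_t1\|\big)_+\big\|\xrightarrow[n\to\infty]{}\|T_t1\|.
$$
If $a=b$, this says that $\lambda_n\to\infty$. Otherwise $\|T_t1\|\le Ce^{-\lambda t}$, and letting $t\to\infty$ we get $\liminf\lambda_n\ge\lambda$.

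For strict monotonicity it is enough to compare two confining windows, with $S\subsetneq S'$. Let $O$ be a ball with $\overline O\subset S'\setminus S$. One has $T'_t\varphi\ge e^{-\lambda t}\varphi$, and $\varphi=0$ on $O$. By Lemma~\ref{reg}(3), there are $t,\delta>0$ such that $e^{\lambda t}T'_t\varphi\ge\varphi+\delta1_O$. Therefore
$$
e^{\lambda kt}T'_{kt}\varphi\ge\delta\sum_{j<k}e^{\lambda jt}T'_{jt}1_O .
$$
If $\lambda'=\lambda$, then by Lemma~\ref{spec} the left side is bounded in $k$ and the right side tends to $\infty$. Hence $\lambda'<\lambda$.
\end{proof}

\section{Inhomogeneous Mandelbrot measures inside the Brownian path and simultaneous estimate of their dimensions}\label{sec3}

From now on $\nu=(d-2)/2$. Section~\ref{s31} introduces pieces of path along which the occupation ratio stays in a given window. Section~\ref{s32} uses them to select the nodes of a tree of time intervals. The resulting measures are built in Section~\ref{s33}, and the densities at the selected points are identified in Section~\ref{s34}.

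\subsection{Preliminary observations, and definition of the patterns}\label{s31}

Let $p_t(v)$ be the density of $N(0,tI_4)$. Under $\PP^L_v$, let $\beta$ be a Brownian bridge in $\R^4$ from $v$ to $0$ of duration $L$, and let $V$ be an independent squared Bessel process of dimension $0$ started at $|v|^2$. Set $\widetilde\ell(y)=|\beta_y|^2$ for $0\le y\le L$, and $\widetilde\ell(y)=V_{-y}$ for $y\le0$.

\begin{lemma}\label{RK}
Consider two independent Brownian motions in $\R^d$, started on the unit sphere and stopped on the sphere of radius $e^L>1$. The total time that they spend in $B(0,e^s)$, $s\le L$, is $\int_{-\infty}^se^{2y}\ell(y)\,dy$, where $\ell$ is a continuous process such that, for all measurable $F\ge0$,
$$
\E F(\ell)=e^{2\nu L}\int_{\R^4}p_L(v)\,\E^L_v\Big[F(\widetilde\ell)\exp\Big(-\frac{\nu^2}2\int_{-\infty}^L\widetilde\ell\Big)\Big]dv .
$$
\end{lemma}

\begin{proof}
By Lamperti's representation \cite[Ch.~XI]{RY}, the logarithm of the modulus of each motion is a time change of a linear Brownian motion $\xi$ with drift $\nu$, started at $0$, the original time being $\int e^{2\xi}$. So $\ell$ is the sum of the occupation densities of two independent copies of $\xi$ stopped at $L$. By Girsanov's theorem, each stopped copy has density $e^{\nu L-\nu^2H/2}$ with respect to the driftless law, where $H$ is its duration, that is, the integral of its occupation density.

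In the driftless case, the first Ray--Knight theorem \cite[Ch.~XI]{RY} says that the occupation density, read downwards from $L$, is a squared Bessel process started at $0$, of dimension $2$ down to level $0$ and of dimension $0$ afterwards. The sum of two copies has dimensions $4$ and $0$. On $[0,L]$ it is thus the squared modulus of a Brownian motion in $\R^4$, which we condition on its endpoint $v$ and reverse.
\end{proof}

We will combine this with the fact that, on $[0,L-h]$, the measure $p_L(v)\PP^L_v$ has density $p_h(\beta_{L-h})$ with respect to Wiener measure started at $v$.

Fix a rational $c>0$ for the rest of Section~\ref{sec3}. Let $e_1$ be a unit vector, and set
$$
r_*=\sqrt{2/c},\qquad\gamma(s)=r_*\sqrt s\,e_1 .
$$
Two copies of $\gamma$ spend a total time $cr^2$ in $B(0,r)$. This curve will serve to join the pieces of path.

A \emph{type} is a triple of rationals $w=(a,b,\eta)$ with $0<a<c<b$, $0<\eta\le1/10$ and $\lambda(a,b)<d$. Types exist, since $\lambda$ is continuous and $\lambda(0,\infty)=d-2$. For a pair $\omega=(\omega^+,\omega^-)$ of continuous paths $[1,n]\to\R^d$ started at $\gamma(1)$, set
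$$
f_\omega(r)=r^{-2}\Big(2+\sum_\pm\Leb\{s\in[1,n]:|\omega^\pm(s)|\le r\}\Big).
$$
The set $G_n(w)$ of \emph{patterns} consists of the pairs such that:
\begin{itemize}
\item[(P1)] $|\omega^\pm(n)-\gamma(n)|\le\eta r_*\sqrt n$;
\item[(P2)] $(1-\eta)r_*\le|\omega^\pm|\le(1+\eta)r_*\sqrt n$ on $[1,n]$;
\item[(P3)] $a-\eta\le f_\omega\le b+\eta$ on $[r_*,r_*\sqrt n]$, and on $[2r_*,r_*\sqrt n/2]$ the function $f_\omega$ takes a value $\le a+\eta$ and a value $\ge b-\eta$.
\end{itemize}
Let $g_n(w)$ be the probability of $G_n(w)$ for two independent Brownian motions.

\begin{lemma}\label{pattern}
For each type $w=(a,b,\eta)$ there is $C$ such that $g_n(w)\ge C^{-1}n^{(d-\lambda(a,b))/2-1}$ for all large $n$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ with $(11c+1)\varepsilon\le\eta$, $\varepsilon<c/2$ and $[c-\varepsilon,c+\varepsilon]\subset(a,b)$. Set $R=r_*\sqrt n/2$ and $L=\log(R/r_*)$. Let $s^\pm$ be the time at which $\omega^\pm$ reaches the sphere of radius $R$.

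\emph{Up to the times $s^\pm$.} Let $f^0$ be defined like $f_\omega$, from the paths up to these times. After Brownian scaling by $r_*$, Lemma~\ref{RK} applies, and
$$
M_s:=f^0(r_*e^s)=e^{-2s}\Big(c+\int_{-\infty}^se^{2y}\ell(y)\,dy\Big),\qquad0\le s\le L.
$$
This process obeys \eqref{M}, with $\ell$ in place of $|\beta|^2$, and $M_L=(s^++s^-)/R^2$. Let $H$ be the event that:
\begin{itemize}
\item[(i)] $\ell=0$ on $(-\infty,-\varepsilon]$ and $\int_{-\infty}^0\ell\le\varepsilon$;
\item[(ii)] $a<M<b$ on $[0,L]$, and on $[1,L]$ the process $M$ takes a value $<a+\varepsilon$ and a value $>b-\varepsilon$;
\item[(iii)] $|M_L-c|<\varepsilon$.
\end{itemize}
We claim that $\PP(H)\ge C^{-1}e^{(2\nu-\lambda(a,b))L}$ for large $L$.

By scaling, there is $v_0>0$ such that $V$ satisfies (i) with probability at least $1/2$ when $|v|\le v_0$. Then $(v,M_0)$ lies in the compact set $Q=B(0,v_0)\times[c,c+\varepsilon]$ of $S$. Choose open balls $O_1,O_2,O_3$ whose closures lie in $S$, and respectively in $\{m<a+\varepsilon\}$, $\{m>b-\varepsilon\}$ and $\{|v|<1,\ |m-c|<\varepsilon/2\}$. Put $h=\varepsilon/(8+4b)$. A bridge of duration $h$ from $v'$ to $0$, where $(v',m')\in O_3$, stays in $B(0,2)$ with probability bounded below. It then keeps $M$ within $\varepsilon$ of $c$, and its exponential weight is at least $e^{-2\nu^2h}$. Also $p_h(v')$ is bounded below. Lemma~\ref{RK} and the Markov property give, for a fixed large $t_1\ge1$,
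$$
\PP(H)\ge C^{-1}e^{2\nu L}\,\inf_QK_{t_1}1_{O_1}\cdot\inf_{O_1}K_{t_1}1_{O_2}\cdot\inf_{O_2}K_{L-2t_1-h}1_{O_3},
$$
and the claim follows from \eqref{low}.

\emph{After the times $s^\pm$.} Take $R$ as unit of length and $R^2$ as unit of time. The final time becomes $2c$, the target $\gamma(n)$ becomes $2e_1$, and on $H$ one has $s^++s^-=M_L<3c/2$. Let $k^\pm:[s^\pm,2c]\to\R^d$ be a curve from $\omega^\pm(s^\pm)$ to $2e_1$ such that $|k^\pm|^2$ is affine, with speed bounded in terms of $c$ only. By the strong Markov property and the Cameron--Martin theorem, the conditional probability that both paths stay within $\varepsilon$ of these curves is bounded below, uniformly in $n$. On this event and $H$, (P1) and (P2) hold for large $n$.

Let $f^1$ be the function obtained when the paths follow $k^\pm$ exactly. It equals $f^0$ for $r\le1$, and for $1\le r\le2$,
$$
f^1(r)=\frac1{r^2}M_L+\Big(1-\frac1{r^2}\Big)\frac{4c-M_L}3\in(c-\varepsilon,c+\varepsilon).
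$$
The two curves spend a total time at most $16cr\varepsilon/3$ in the shell $r-\varepsilon\le|x|\le r+\varepsilon$, and no time there if $r<1-\varepsilon$. Hence $|f_\omega-f^1|\le11c\varepsilon$, and (P3) follows. Since $e^L=\sqrt n/2$ and $2\nu=d-2$, the lemma is proved.
\end{proof}

\subsection{A tree of time intervals, and definition of a set of parameters}\label{s32}

Extend $W$ to a two-sided Brownian motion. Set $\tau_n=\prod_{k\le n}k^{-k}$, so that $\tau_{n-1}=n^n\tau_n$ and $\log(1/\tau_n)\sim\frac12n^2\log n$. For $n\ge20$, a \emph{node} $u$ of generation $|u|=n$ is a pair $(n,t_u)$ with $t_u\in n^{10}\tau_n\mathbb Z$. Its \emph{cell} is
$$
I_u=\big[t_u-(1+n^{-10})\tau_n,\ t_u+(1+n^{-10})\tau_n\big].
$$
Distinct cells of generation $n$ are at distance at least $\tau_n$. The children of a node $u$ of generation $n-1$ are the nodes $u'$ of generation $n$ with
$$
t_{u'}=t_u+jn^{10}\tau_n,\qquad0\le j<n^{n-20}.
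$$
They satisfy
\begin{equation}\label{nest}
0\le t_{u'}-t_u\le n^{-10}\tau_{n-1},\qquad I_{u'}\subset[t_{u'}-\tau_{n-1},t_{u'}+\tau_{n-1}]\subset I_u.
\end{equation}

Let $U_n$ be the union of the cells of generation $n$. Take independent two-sided Brownian motions $\widetilde W^{(n)}$, independent of $W$, and define the resampled Brownian motion $W^{(n)}$ by
$$
dW^{(n)}=\one_{\R\setminus U_n}\,dW+\one_{U_n}\,d\widetilde W^{(n)},\qquad W^{(n)}_0=0.
$$
For a node $u$ of generation $n$ and $\sigma\in\Sigma_n=\{n^k\tau_n:0\le k<n\}$, set
$$
\omega^\pm_{u,\sigma}(s)=\gamma(1)+\sigma^{-1/2}\big(W^{(n)}(t_u\pm\sigma s)-W^{(n)}(t_u\pm\sigma)\big),\qquad1\le s\le n.
$$
Let $A(u,w)$ be the event that $\omega_{u,\sigma}\in G_n(w)$ for all $\sigma\in\Sigma_n$. The time intervals involved have disjoint interiors, so $\PP(A(u,w))=g_n(w)^n$. The mean number of children $u'$ of a node of generation $n-1$ for which $A(u',w)$ holds is therefore $N_n(w)=n^{n-20}g_n(w)^n$. By Lemma~\ref{pattern},
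\begin{equation}\label{mean}
\liminf_{n\to\infty}\frac{\log N_n(w)}{n\log n}\ge\frac{d-\lambda(a,b)}2>0\qquad\text{for every type }w=(a,b,\eta).
\end{equation}

The purpose of the resampling is the following \emph{branching property}. By \eqref{nest}, all the events $A(u',w)$ attached to the children $u'$ of a node $u$ of generation $n-1$ are determined by the increments of $W$ on $I_u\setminus U_n$ and of $\widetilde W^{(n)}$ on $I_u$. The cells of the strict descendants of $u$ lie in $U_n$. So these families of events are independent when $u$ runs over the nodes of one generation and all their descendants.

Enumerate the types as $w_1,w_2,\dots$, and set
$$
\mathcal W_n=\{w_i:\ i\le n,\ N_n(w_i)\ge n^{\sqrt n}\}.
$$
By \eqref{mean}, each type belongs to $\mathcal W_n$ for all large $n$. Fix a large integer $n_*$ such that $w_1\in\mathcal W_n$ for $n\ge n_*$. From now on all nodes have generation at least $n_*$. Our set of parameters is the compact product
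$$
\mathcal R=\prod_{n>n_*}\mathcal W_n ,
$$
and $\varrho^0\in\mathcal R$ denotes the constant sequence equal to $w_1$.

\subsection{Construction of the measures indexed by $\mathcal R$, and lower bounds for their dimensions}\label{s33}

Let $\varrho\in\mathcal R$, and let $u$ be a node of generation $k$. A descendant $u'$ of $u$ is \emph{$\varrho$-selected from $u$} if $A(u'',\varrho_{|u''|})$ holds for every $u''\ne u$ on the ancestral line from $u$ to $u'$, including $u'$. Let $\mathcal S_n(\varrho,u)$ be the set of such nodes of generation $n$, and define
$$
\pi_{k,n}(\varrho)=\prod_{k<i\le n}N_i(\varrho_i),\qquad Y_n(\varrho,u)=\frac{\#\mathcal S_n(\varrho,u)}{\pi_{k,n}(\varrho)},\qquad\mathcal K(\varrho,u)=\bigcap_{n\ge k}\ \bigcup_{u'\in\mathcal S_n(\varrho,u)}I_{u'}.
$$

\begin{proposition}\label{cascade}
With probability 1, the following hold.
\begin{enumerate}
\item For every node $u$, the functions $Y_n(\cdot,u)$ converge uniformly on $\mathcal R$ to a continuous function $Y(\cdot,u)$. For every $\varrho$, there is a measure $\mu_{\varrho,u}$ on $\mathcal K(\varrho,u)$ which gives mass $Y(\varrho,u')/\pi_{|u|,n}(\varrho)$ to the cell of each $u'\in\mathcal S_n(\varrho,u)$.
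\item For every large $k$ there is a node $u$ of generation $k$ with $I_u\subset(0,1)$ and $Y(\varrho^0,u)>0$.
\item For every $u$ and $\varrho$ such that $Y(\varrho,u)>0$,
$$
\dim_H\mathcal K(\varrho,u)\ge\liminf_{n\to\infty}\frac{\log\pi_{|u|,n}(\varrho)}{\log(1/\tau_n)}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We follow the scheme of \cite{AB}. Let $k=|u|$. By the branching property, $Y_n(\varrho,u)$ is a martingale of mean $1$. A node of generation $n-1$ has at most $n^n$ children, so the variance of its number of selected children is at most $n^nN_n(\varrho_n)$. Hence
$$
\E\big(Y_n(\varrho,u)-Y_{n-1}(\varrho,u)\big)^2\le\frac{n^n}{\pi_{k,n}(\varrho)}\le n^n\prod_{k<i\le n}i^{-\sqrt i}.
$$
This difference depends only on $(\varrho_{k+1},\dots,\varrho_n)$, which takes at most $\prod_{k<i\le n}i$ values. Therefore
$$
\Big\|\sup_{\varrho}|Y_n(\varrho,u)-Y_{n-1}(\varrho,u)|\Big\|_{L^2}\le\Big(n^n\prod_{k<i\le n}i^{1-\sqrt i}\Big)^{1/2}.
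$$
The right side is at most $(2k)^k$ for $n\le2k$. For $n>2k$ it is at most $n^{-n}$, because $n_*$ is large and so each factor with $i>n/2$ is at most $n^{-6}$. Summing over $n$ gives uniform convergence, almost surely and in $L^2$, and
\begin{equation}\label{Ystar}
\E\,Y^*(u)^2\le k^{4k},\qquad\text{where }Y^*(u)=\sup_\varrho Y(\varrho,u).
\end{equation}
The prescribed masses are additive over children, so they define a measure.

(2) By \eqref{Ystar} and the Cauchy--Schwarz inequality, $\PP(Y(\varrho^0,u)>0)\ge k^{-4k}$. For large $k$ there are more than $k^{5k}$ cells of generation $k$ in $(0,1)$, and the corresponding events are independent. The Borel--Cantelli lemma concludes.

(3) Let $\chi_n(\varrho)=\sum_{u'\in\mathcal S_n(\varrho,u)}\mu_{\varrho,u}(I_{u'})^2$. Then
$$
\pi_{k,n}(\varrho)\chi_n(\varrho)\le\pi_{k,n}(\varrho)^{-1}\sum_{u'\in\mathcal S_n(\varrho,u)}Y^*(u')^2 .
$$
The right side depends on $\varrho$ only through a prefix, which takes at most $n^n$ values. For each prefix its mean is at most $n^{4n}$, by \eqref{Ystar} and the branching property. So, almost surely, for all large $n$ and all $\varrho$,
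$$
\chi_n(\varrho)\le n^{6n}/\pi_{k,n}(\varrho).
$$
In particular $\mu_{\varrho,u}$ has no atom. By the separation of the cells,
$$
\iint|t-t'|^{-s}\,d\mu_{\varrho,u}(t)\,d\mu_{\varrho,u}(t')\le\sum_{n\ge k}\tau_{n+1}^{-s}\chi_n(\varrho).
$$
As $\log\tau_{n+1}\sim\log\tau_n$ and $n\log n=o(\log(1/\tau_n))$, the series converges for every positive $s$ below the stated lower limit. The energy method \cite[Ch.~4]{MP} gives the result.
\end{proof}

\subsection{Densities at the selected points}\label{s34}

We now return from the resampled motions to $W$.

\begin{proposition}\label{dens}
With probability 1, there is $n_0$ such that the following hold for every node $o$ with $|o|\ge n_0$ and $I_o\subset(0,1)$, every $\varrho\in\mathcal R$ and every $t\in\mathcal K(\varrho,o)$.
\begin{enumerate}
\item $W_s\ne W_t$ for all $s\in I_o\setminus\{t\}$.
\item If $\varrho_n\to(a,b,0)$, where $b=\infty$ is allowed, then $r^{-2}\Leb\{s\in I_o:|W_s-W_t|\le r\}$ has lower limit $a$ and upper limit $b$ as $r\to0$.
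\end{enumerate}
\end{proposition}

\begin{proof}
We begin with two estimates which do not involve $\varrho$. Since $\log(1/\tau_n)\le n^2\log n$, L\'evy's modulus of continuity gives, almost surely for all large $n$,
\begin{equation}\label{levy}
|W_s-W_{s'}|\le n^{-2}\sqrt{\tau_n}\qquad\text{if }s,s'\in[-1,2],\ |s-s'|\le3n^{-10}\tau_n .
\end{equation}
Next let $|u|=n$ and $\sigma\in\Sigma_n$. The interval between $t_u\pm\sigma$ and $t_u\pm n\sigma$ meets $I_u$ in length at most $n^{-10}\tau_n$. It meets at most $3n\sigma/(n^{10}\tau_n)$ other cells of generation $n$, each of length at most $4\tau_n$. So it meets $U_n$ in length at most $13n^{-9}\sigma$. As $d(W-W^{(n)})=\one_{U_n}d(W-\widetilde W^{(n)})$, the Gaussian maximal inequality shows that
\begin{equation}\label{resamp}
\sup_{\sigma\le s\le n\sigma}\big|(W-W^{(n)})(t_u\pm s)-(W-W^{(n)})(t_u\pm\sigma)\big|\le n^{-2}\sqrt\sigma
\end{equation}
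fails with probability at most $Ce^{-n^5/C}$. There are at most $e^{Cn^2\log n}$ pairs $(u,\sigma)$ with $t_u\in[0,1]$. So, almost surely, \eqref{resamp} holds for all of them when $n$ is large. Choose $n_0$ such that \eqref{levy} and \eqref{resamp} hold for $n\ge n_0$, and $3n_0^{-2}/r_*\le1/100$.

Fix $o$, $\varrho$ and $t$. Let $u_n$ be the node of generation $n\ge|o|$ whose cell contains $t$. By \eqref{nest}, $0\le t-t_{u_n}\le2n^{-10}\tau_n$. Put $\sigma_0=\tau_{|o|}$, and list the elements of $\bigcup_{n>|o|}\Sigma_n$ as $\sigma_1>\sigma_2>\cdots$. If $\sigma_j\in\Sigma_n$, then $\sigma_{j-1}=n\sigma_j$, and we write
$$
\omega_j=\omega_{u_n,\sigma_j},\qquad(a_j,b_j,\eta_j)=\varrho_n,\qquad\varepsilon_j=3n^{-2}/r_* .
$$
Thus $\omega_j$ is a pattern of type $(a_j,b_j,\eta_j)$. For $j\ge0$ let $r_j=r_*\sqrt{\sigma_j}$, so that $r_j\le r_{j-1}/2$. We compare the true paths $X^\pm(s)=W_{t\pm s}-W_t$ with the juxtaposed patterns
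$$
x^\pm(s)=\sqrt{\sigma_j}\,\omega_j^\pm(s/\sigma_j),\qquad\sigma_j\le s<\sigma_{j-1}.
$$
By \eqref{resamp} and two applications of \eqref{levy}, for $\sigma_j\le s\le\sigma_{j-1}$,
\begin{equation}\label{piece}
\big|X^\pm(s)-X^\pm(\sigma_j)-\big(\sqrt{\sigma_j}\,\omega_j^\pm(s/\sigma_j)-\gamma(\sigma_j)\big)\big|\le\varepsilon_jr_j .
\end{equation}
Let $\delta_j=\max_\pm|X^\pm(\sigma_j)-\gamma(\sigma_j)|$, which tends to $0$. Taking $s=\sigma_{j-1}$ and using (P1), we get $\delta_{j-1}\le\delta_j+(\eta_j+\varepsilon_j)r_{j-1}$. Hence $\delta_j\le2r_j\sup_{i>j}(\eta_i+\varepsilon_i)$. By \eqref{piece} and (P2), for $\sigma_j\le s<\sigma_{j-1}$,
\begin{equation}\label{compare}
|X^\pm(s)-x^\pm(s)|\le3r_j\sup_{i\ge j}(\eta_i+\varepsilon_i),\qquad|x^\pm(s)|\ge0.9\,r_j .
\end{equation}

(1) As $\eta_i+\varepsilon_i\le0.11$, we have $X^\pm(s)\ne0$ for $0<s<\sigma_0$, and $|X^\pm(\sigma_0)|\ge r_0-\delta_0\ge r_0/2$. The remaining points of $I_o$ lie within $3|o|^{-10}\tau_{|o|}$ of $t\pm\sigma_0$, and \eqref{levy} takes care of them.

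(2) Now $\eta_j\to0$, so $|X^\pm(s)|/|x^\pm(s)|\to1$ as $s\to0$, by \eqref{compare}. Set
$$
\Theta(r)=\sum_\pm\Leb\{0<s<\sigma_0:|x^\pm(s)|\le r\}.
$$
By (1) and \eqref{compare}, only times close to $t$ matter when $r$ is small. So for each $\varepsilon>0$ the occupation time in (2) lies between $\Theta((1-\varepsilon)r)$ and $\Theta((1+\varepsilon)r)$ for small $r$, and it suffices to study $\Theta(r)/r^2$.

For $j\ge2$ let $J_j=[(1+\eta_{j+1})r_j,(1-\eta_{j-1})r_{j-1})$, and take $r\in J_j$. By (P2), the pieces of $x^\pm$ with index $>j$ lie in $B(0,r)$, and those with index $<j$ avoid it. The former last a total time $2\sigma_j$, so
$$
\Theta(r)/r^2=f_{\omega_j}(r/\sqrt{\sigma_j}).
$$
Since $J_j\supset[2r_j,r_{j-1}/2]$, (P3) shows that the lower and upper limits of $\Theta(r)/r^2$ along $\bigcup_jJ_j$ are $a$ and $b$. The function $\Theta$ is monotone, and the ratio of the endpoints of the gap between $J_{j+1}$ and $J_j$ tends to $1$. So the gaps do not change these limits.
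\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec4}

Since $E(a,b)\subset\widehat E(a,b)$ and $\dim_H\le\dim_P$, it suffices to bound $\dim_P\widehat E(a,b)$ from above and $\dim_HE(a,b)$ from below, and to decide when the sets are empty.

\subsection{Upper bounds for the packing dimensions of the sets $\widehat E(a,b)$}

\begin{lemma}\label{first}
Fix a confining window $(a,b)$ and $h>0$. For $L\ge h+1$, consider two independent Brownian motions started at $0$ and stopped on the sphere of radius $e^L$. The probability that their total time in $B(0,r)$ lies in $(ar^2,br^2)$ for all $r\in[1,e^{L-h}]$ is at most $Ce^{(2\nu-\lambda(a,b))L}$.
\end{lemma}

\begin{proof}
Let $m_0$ be the sum of the two exit times from the unit ball. The mean exit time from any starting point is at most $1/d$, and $\kappa<d$. So $\E e^{\kappa m_0}<\infty$, by Khas'minskii's lemma. The radial motions after these times are independent of $m_0$, and Lemma~\ref{RK} applies to them. The ratio of the occupation time to $r^2$ at $r=e^s$ obeys \eqref{M}, with
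$$
M_0=m_0+\int_{-\infty}^0e^{2y}\ell(y)\,dy .
$$
Discard the exponential weight on $[L-h,L]$, bound $p_h$ by a constant, and apply \eqref{up}. As $\lambda=\lambda(a,b)$ is the exponent there and $M_0\le m_0+\int V$, the probability is at most
$$
Ce^{2\nu L}e^{-\lambda(L-h)}\,\E e^{\kappa m_0}\int_{\R^4}g(v)\,\E^L_v\Big[e^{(\kappa-\nu^2/2)\int V}\Big]dv .
$$
The last expectation is at most $1$, and $g$ is integrable.
\end{proof}

\begin{proposition}\label{upper}
With probability 1, for all $(a,b)\in\mathcal D$, one has $\dim_P\widehat E(a,b)\le d-\lambda(a,b)$ if $\lambda(a,b)\le d$, and $\widehat E(a,b)=\emptyset$ otherwise.
\end{proposition}

\begin{proof}
If $d=2$ and $b=\infty$, the bound is trivial. Fix a confining window $(a',b')$, and numbers $a''\le b''$ with $a'<a''$ or $a'=a''=0$, and $b''<b'$ or $b'=b''=\infty$. Fix also $0<r_0<R$, and put $\lambda'=\lambda(a',b')$. Let $X$ be empty if $\operatorname{diam}W([0,1])\ge R$. Otherwise, let $X$ be the set of $x\in\Gamma$ at distance at least $3r_0$ from $W_0$ and $W_1$ such that $a''\le\mathcal T(x,r)/r^2\le b''$ for all $r\le2r_0$.

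Let $\varepsilon>0$ be small, $\delta=2^{-k}$ and $r_\delta=\delta^{1/2-\varepsilon}$. Call $t\in\delta\mathbb Z\cap[0,1]$ \emph{good} if $\operatorname{diam}W([0,1])<R$, the point $W_t$ is at distance at least $2r_0$ from $W_0$ and $W_1$, and $a'<\mathcal T(W_t,r)/r^2<b'$ for all $r\in[r_\delta,r_0]$. By L\'evy's modulus of continuity, for small $\delta$ every $x\in X$ is within $o(r_\delta)$ of some $W_t$ with $t\in\delta\mathbb Z\cap[0,1]$, uniformly in $x$. Such a $t$ is good.

Condition on $W|_{[0,1]}$, and suppose that $t$ is good. With probability bounded below in terms of $r_0$ and $R$, the continuations of $W$ after time $1$ and before time $0$ both leave $B(W_t,R)$ before they hit $B(W_t,r_0)$. In that case, for $r\le r_0$, $\mathcal T(W_t,r)$ is the total time spent in $B(0,r)$ by the two Brownian motions $W_{t\pm s}-W_t$ stopped at radius $R$. By scaling and Lemma~\ref{first},
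$$
\PP(t\text{ is good})\le Cr_\delta^{\lambda'-2\nu}.
$$
By Markov's inequality and the Borel--Cantelli lemma, the number of good times is eventually at most $\delta^{-1-\varepsilon}r_\delta^{\lambda'-2\nu}$. Letting $\varepsilon\to0$, we find that almost surely the upper box dimension of $X$ is at most $2+2\nu-\lambda'=d-\lambda'$, and that $X$ is empty if $\lambda'>d$.

This holds simultaneously for all rational or infinite values of the parameters. Given $(a,b)\in\mathcal D$, take such $a'<a''<a$ (all zero if $a=0$) and $b<b''<b'$ (all infinite if $b=\infty$). Then $\widehat E(a,b)$ is covered by countably many sets $X$, as $r_0$ and $R$ vary. Let $(a',b')\to(a,b)$, and use the continuity of $\lambda$.
\end{proof}

\subsection{Lower bounds for the Hausdorff dimensions of the sets $E(a,b)$}\label{s42}

Proposition~\ref{dens} ignores the visits that $W$ makes outside $I_o$. The next statement excludes them, for a whole cylinder of parameters.

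\begin{proposition}\label{simple}
Fix a rational $c>0$. With probability 1, there are a node $o$ as in Proposition~\ref{dens}, a descendant $u$ of $o$, and an integer $n_1$, such that:
\begin{enumerate}
\item $W(I_u)$ is disjoint from $F_o=W([0,1]\setminus\operatorname{int}I_o)$;
\item if $\varrho_n=\varrho^0_n$ for all $n\le n_1$, then $Y(\varrho,u)>0$ and $\mathcal K(\varrho,u)\subset\mathcal K(\varrho,o)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a node $o$ with $I_o\subset(0,1)$. The measure $\mu_{\varrho^0,o}$ is determined by the auxiliary motions and the increments of $W$ on $I_o$. These are independent of the two Brownian motions formed by the increments of $W$ to the left and to the right of $I_o$. A Brownian motion in dimension $d\ge2$ almost surely misses any given point other than its starting point. By Fubini's theorem, almost surely, for $\mu_{\varrho^0,o}$-almost every $t$, either $W_t\in W(\partial I_o)$ or $W_t\notin F_o$. This holds for all $o$ at once.

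By Proposition~\ref{cascade}(2), choose $o$ with $|o|\ge n_0$ and $Y(\varrho^0,o)>0$. Proposition~\ref{dens}(1) rules out the first alternative. So there is $t^*$ in the support of $\mu_{\varrho^0,o}$ with $W_{t^*}\notin F_o$. Since $F_o$ is closed, (1) holds for a node $u$ of large generation whose cell contains $t^*$. This node is $\varrho^0$-selected from $o$, and $Y(\varrho^0,u)>0$. As $Y(\cdot,u)$ is continuous, (2) holds for $n_1\ge|u|$ large enough.
\end{proof}

We work on the event of probability 1 on which Propositions~\ref{cascade}, \ref{dens} and \ref{simple} hold for all rational $c>0$, and on which $\dim_HW(K)=2\dim_HK$ for every $K\subset[0,1]$. The last property is Kaufman's uniform doubling theorem, valid for $d\ge2$ \cite[Ch.~9]{MP}.

Let $(a,b)\in\mathcal D$ with $\lambda(a,b)\le d$. Then $a<b$, and we pick a rational $c\in(a,b)$. There are types $w^{(k)}=(a_k,b_k,\eta_k)$ converging to $(a,b,0)$. If $\lambda(a,b)<d$, this follows from the continuity of $\lambda$. If $\lambda(a,b)=d$, the window is confining and differs from $(0,\infty)$, by Proposition~\ref{plambda}(1). It can thus be enlarged by an arbitrarily small amount, which makes $\lambda$ smaller than $d$, and we approximate the enlarged windows. In both cases $\lambda(a_k,b_k)\to\lambda(a,b)$.

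Take $o$, $u$ and $n_1$ from Proposition~\ref{simple}. By \eqref{mean}, there are integers $n_1<l_1<l_2<\cdots$ such that, for $n\ge l_k$,
$$
w^{(k)}\in\mathcal W_n\qquad\text{and}\qquad\frac{\log N_n(w^{(k)})}{n\log n}\ge\frac{d-\lambda(a_k,b_k)}2-\frac1k .
$$
Define $\varrho\in\mathcal R$ by $\varrho_n=w_1$ for $n<l_1$, and $\varrho_n=w^{(k)}$ for $l_k\le n<l_{k+1}$. Then $Y(\varrho,u)>0$, so $\mathcal K(\varrho,u)\ne\emptyset$. Since $\log(1/\tau_n)=\sum_{i\le n}i\log i$, Proposition~\ref{cascade}(3) gives
$$
\dim_H\mathcal K(\varrho,u)\ge\frac{d-\lambda(a,b)}2 .
$$
For $t\in\mathcal K(\varrho,u)$, the point $W_t$ is outside the closed set $F_o$. So $W_t\in\Gamma$, and for small $r$ only times in $I_o$ contribute to $\mathcal T(W_t,r)$. By Proposition~\ref{dens}(2), $W(\mathcal K(\varrho,u))\subset E(a,b)$. Hence $E(a,b)$ is non-empty, and Kaufman's theorem gives $\dim_HE(a,b)\ge d-\lambda(a,b)$. Together with Proposition~\ref{upper}, this proves Theorem~\ref{main}.\qed

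\section{Proofs of Corollaries~\ref{thick} and~\ref{thin}}\label{sec5}

Write $\lambda_\theta$ for the exponent obtained when $\nu$ is replaced by $\theta\ge0$. By \eqref{intbeta}, on $\{\zeta>t\}$ one has $2at-m\le\int_0^t|\beta|^2\le2bt+b$. Consequently,
\begin{align*}
\lambda(a,\infty)&\ge\lambda_\theta(a,\infty)+(\nu^2-\theta^2)a&&\text{if }\theta\le\nu,\\
\lambda(0,b)&\ge\lambda_\theta(0,b)-(\theta^2-\nu^2)b&&\text{if }\theta\ge\nu .
\end{align*}
For $\theta>0$, Proposition~\ref{plambda} shows that $\lambda_\theta>2\theta$ on every window other than $(0,\infty)$. Taking $\theta=1/a$ and $\theta=1/b$, we obtain
\begin{equation}\label{strict}
\lambda(a,\infty)>\nu^2a+\frac1a\quad\text{if }\nu a\ge1,\qquad\lambda(0,b)>\nu^2b+\frac1b\quad\text{if }\nu b\le1 .
\end{equation}
So $\lambda(\cdot,\infty)$ increases continuously and strictly from $d-2$ to $\infty$ when $d\ge3$. Likewise $\lambda(0,\cdot)$ decreases continuously and strictly from $\infty$ to $d-2$ when $d\ge2$. This defines $a_d$ and $b_d$. The almost sure statements are Theorem~\ref{main} for the sets $\widehat E(a,\infty)$ and $\widehat E(0,b)$.

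Next, $2-I_d(a)$ equals $2$ for $\nu a\le1$, and $d-\nu^2a-1/a$ for $\nu a\ge1$. By \eqref{strict} and the inequality $\lambda(a,\infty)>d-2$, it always exceeds $d-\lambda(a,\infty)$. The roots of $\nu^2x+1/x=d$ are $2/(d\pm2\sqrt{d-1})$, only the smaller one being present when $d=2$. So \eqref{strict} also gives $a_d<C_d$ and $b_d>2/(d+2\sqrt{d-1})$.

For the remaining bounds, let $d\ge3$. Under $\widetilde\PP_z$, let $\beta$ be the Ornstein--Uhlenbeck process with drift $-\nu\beta$. By Girsanov's theorem, the density of $\widetilde\PP_z$ with respect to $\PP_z$ up to time $t$ is
$$
\exp\Big(2\nu t-\frac\nu2\big(|\beta_t|^2-|v|^2\big)-\frac{\nu^2}2\int_0^t|\beta_s|^2ds\Big).
$$
So by \eqref{up} and \eqref{low}, for a fixed $z\in S$, a ball $O\subset S$ and large $t$,
\begin{equation}\label{OU}
C^{-1}e^{-(\lambda-2\nu)t}\le\widetilde\PP_z(\zeta>t,\ Z_t\in O)\le\widetilde\PP_z(\zeta>t)\le Ce^{-(\lambda-2\nu)t}.
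\end{equation}
The generator $\frac12\Delta_v-\nu v\cdot\nabla_v+(|v|^2-2m)\partial_m$ maps
$$
h(v,m)=(\nu-1)m+\tfrac12|v|^2-1
$$
to $-2h$. Hence $e^{2t}h(Z_t)$ is a $\widetilde\PP_z$-martingale, and
\begin{equation}\label{stop}
h(z)=\widetilde\E_z\big[e^{2\zeta}h(Z_\zeta);\ \zeta\le t\big]+e^{2t}\,\widetilde\E_z\big[h(Z_t);\ \zeta>t\big].
\end{equation}
All the moments of $h(Z_t)$ are bounded in $t$. So if $\lambda>d$, that is $\lambda-2\nu>2$, the last term tends to $0$, by \eqref{OU} and H\"older's inequality.

Consider the window $(1/\nu,\infty)$. At time $\zeta$ one has $M=1/\nu$ and $M'\le0$, so $|\beta_\zeta|^2\le2/\nu$ and $h(Z_\zeta)\le0$. If $\lambda>d$, then \eqref{stop} would give $h\le0$ on $S$, which is false for large $|v|$. Thus $a_d\ge1/\nu$.

For the window $(0,1/\nu)$, the exit takes place at $M=1/\nu$ with $M'\ge0$, so $h(Z_\zeta)\ge0$. If $\lambda>d$, then $h\ge0$ on $S$, which is false near $(0,0)$. Thus $b_d\le1/\nu$.

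Finally let $\nu>1$, and consider the window $(1/(\nu-1),\infty)$. Here $h\ge0$ on $\overline S$ and $h>0$ on $S$. By \eqref{stop}, $e^{2t}\widetilde\PP_z(\zeta>t,Z_t\in O)$ is bounded for any ball $O$ with $\overline O\subset S$. So $\lambda\ge d$ by \eqref{OU}, and $a_d\le1/(\nu-1)=2/(d-4)$.\qed

\section{Relaxation of the conventions in Theorem~\ref{main} and its corollaries}\label{sec6}

By Brownian scaling, the time interval $[0,1]$ may be replaced by any $[0,T]$ with $T$ finite. When $d\ge3$ it may also be replaced by $[0,\infty)$, which is the setting of \cite{DPRZ}. Indeed, by transience, the densities of the total occupation measure at a point agree with those for the horizon $T$ as soon as the integer $T$ is large enough. The upper bounds thus follow by countable stability. In Section~\ref{s42}, one replaces $F_o$ by $W([0,\infty)\setminus\operatorname{int}I_o)$, which is closed by transience, and nothing else changes.

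It remains to consider the endpoints. Brownian scaling is ergodic, and the exit time from the unit ball is unbounded, so $\uD(W_0)=\infty$ almost surely. If $d\ge3$, the total time spent in the unit ball is arbitrarily small with positive probability, so in the same way $\lD(W_0)=0$. By time reversal, the same holds at $W_1$. Points outside the range have zero densities. Consequently, $\Gamma$ may be replaced by $\R^d$ in Corollary~\ref{thick}, and by the whole range in Corollary~\ref{thin}. In particular, almost surely,
$$
\sup_{x\in\R^d}\lD(x)=a_d\quad(d\ge3),\qquad\inf_{0\le t\le1}\uD(W_t)=b_d\quad(d\ge2).
$$

\end{document}
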